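\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\g}{\mathsf{g}}
\newcommand{\Lg}{\mathsf{L}}
\newcommand{\Rs}{\mathsf{R}}
\newcommand{\Ss}{\mathsf{S}}
\newcommand{\Bs}{\mathsf{B}}
\newcommand{\cs}{\mathsf{c}}
\newcommand{\ms}{\mathsf{m}}
\newcommand{\ns}{\mathsf{n}}
\newcommand{\ps}{\mathsf{p}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\ux}{\underline{x}}
\newcommand{\uy}{\underline{y}}
\newcommand{\uz}{\underline{z}}
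\newcommand{\vep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\indic}{\mathbf{1}}

\title[Sharp global-in-time convergence for diffusive Riesz flows]{Sharp global-in-time mean-field convergence for diffusive Riesz flows from deterministic data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study $N$ particles in $\R^d$, $d\geq2$, with Riesz interaction $|x|^{-s}$ and additive noise. For every $0<s<d$, and for conservative, gradient and mixed flows, we bound the expected (truncated) modulated energy, uniformly in time, by its initial value plus $N^{s/d-1}$. This rate is optimal. The limiting density is only assumed bounded. The initial positions are deterministic and satisfy a Frostman-type non-concentration condition, which we remove when $s<\min\{2,d-2\}$. This improves both the range and the rate in a theorem of Rosenzweig and Serfaty, who treated $s<d-2$. The proof controls close encounters by means of a convex function borrowed from sum-of-norms clustering, with bounds that do not depend on the strength of the short-range force.
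\end{abstract}
\maketitle

\section{Introduction}
\subsection{The problem}
Let $d\geq2$ and $\sigma>0$. This article concerns the particle system
\begin{equation}\label{eq:SDE}
dx_i^t=\frac1N\sum_{1\leq j\leq N:\,j\neq i}\M\nabla\g(x_i^t-x_j^t)\,dt+\sqrt{2\sigma}\,dW_i^t,\qquad 1\leq i\leq N,
\end{equation}
started from deterministic, pairwise distinct points $\ux_N^0=(x_1^0,\dots,x_N^0)$ of $\R^d$. The $W_i$ are independent Brownian motions, and
\begin{equation}\label{eq:model}
\g(x)=|x|^{-s},\quad 0<s<d,\qquad\qquad \M=\mathbb J-\theta\mathbb I,\quad \mathbb J^T=-\mathbb J,\quad\theta\geq0.
\end{equation}
The flow is conservative if $\theta=0$ and a gradient flow if $\mathbb J=0$. The exponent $s=d-2$ is the Coulomb one. As $N\to\infty$, the empirical measure $\mu_N^t=\frac1N\sum_i\delta_{x_i^t}$ should approach the solution of
\begin{equation}\label{eq:lim}
\partial_t\mu=-\operatorname{div}(\mu\,\M\nabla\g\ast\mu)+\sigma\Delta\mu .
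\end{equation}
Following \cite{Due16,Ser20,NRS21}, we measure the discrepancy by the modulated energy
\begin{equation}\label{eq:ME}
F_N(\ux_N,\mu)=\iint_{x\neq y}\g(x-y)\,d(\mu_N-\mu)^{\otimes2}(x,y).
\end{equation}

For $0<s<d-2$ and bounded $\mu^0$, Rosenzweig and Serfaty \cite[Theorem 1.2]{RS23} proved that
\begin{equation}\label{eq:RS}
\sup_{t\geq0}\E|F_N(\ux_N^t,\mu^t)|\leq C\big(|F_N(\ux_N^0,\mu^0)|+N^{-\beta}\big)
\end{equation}
for some $\beta>0$, which tends to zero as $s\uparrow d-2$. Unlike estimates based on relative entropy, \eqref{eq:RS} needs neither random initial positions nor any control of $\log\mu$. It leaves two questions. Does such an estimate survive for $d-2\leq s<d$? And can one take $\beta=1-s/d$, the optimal exponent without noise \cite{RS24b,HCRS25}? We answer both positively for initial configurations which do not concentrate on sets of dimension $s$ or less. For $s<\min\{2,d-2\}$ we obtain the optimal exponent for all configurations.

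\subsection{Formal idea}
Both restrictions in \eqref{eq:RS} come from the It\^o correction
\[
2\sigma\iint_{x\neq y}\Delta\g(x-y)\,d(\mu_N-\mu)^{\otimes2}(x,y)
\]
in the evolution of $F_N$. For $s<d-2$, bounding it configuration by configuration costs $N^{(s+2)/d-1}$. For $s>d-2$, the kernel $\Delta\g$ is positive and not integrable. We therefore do not differentiate $F_N$ in the main argument, and treat three ranges of scales separately.

The force between two particles dominates the noise only below the distance $b=N^{-1/s}$, which is much smaller than the typical spacing $N^{-1/d}$. Near this scale we use only that the force is odd and does not attract. For a group of $k$ particles, consider
\[
\Psi(\ux)=\min_{\uz}\Big\{\frac12|\ux-\uz|^2+\delta\sum_{i<j}|z_i-z_j|\Big\}.
\]
This function is convex, its gradient is small, and $\nabla_i\Psi-\nabla_j\Psi=x_i-x_j$ whenever $|x_i-x_j|\leq2\delta$. Hence forces of range $\delta$ cannot decrease $\Psi$, however strong they are, while the noise increases $\Psi$ at a definite rate whenever two particles are close. It follows that close encounters take up little time. A variant of $\Psi$ shows that they move particles very little.

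Between the scales $b$ and $N^{-1/d}$, the particles then behave like independent Brownian motions, and we propagate pair counts with the backward heat flow. Above the scale $N^{-1/d}$, we use Duhamel's formula in $\dot H^{(s-d)/2}$, where the nonlinearity is subcritical as long as $\mu_N(B(x,r))\lesssim r^\al$ for some $\al>s$. This non-concentration bound also keeps the groups small, and we propagate it by a bootstrap.

\subsection{Assumptions and main results}
Throughout, $\mu^0$ is a bounded probability density and $\mu$ is the global solution of \eqref{eq:lim} given by Proposition \ref{prop:PDE}. By Proposition \ref{prop:WP}, the system \eqref{eq:SDE} has a unique global strong solution without collisions. Our assumption on the initial points is that, for some $\al\in(s,d)$ and $A\geq1$,
\begin{equation}\label{eq:F}
\mu_N^0(B(x,r))\leq A\big(r^\al+N^{-1}\big)\qquad\forall x\in\R^d,\ r>0 .
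\end{equation}
This condition puts no lower bound on the distance between two particles.

\begin{thm}\label{thm:main}
Let $d\geq2$, $\sigma>0$, and assume \eqref{eq:model} and \eqref{eq:F}. There is a constant $C$, depending only on $d,s,\sigma,\M,\al,A$ and $\|\mu^0\|_{L^\infty}$, such that for all $N\geq2$ and $t\geq N^{-2/\al}$,
\begin{equation}\label{eq:main}
\E\big(|F_N(\ux_N^t,\mu^t)|\wedge1\big)\leq C\big(|F_N(\ux_N^0,\mu^0)|+N^{\frac sd-1}\big).
\end{equation}
Moreover:
\begin{enumerate}[(i)]
\item If $\min_{i\neq j}|x_i^0-x_j^0|\geq N^{-1/\al}$, then \eqref{eq:main} holds for all $t\geq0$.
\item The truncation $\wedge\,1$ may be omitted if $s<d-2$. It may also be omitted if $\theta>0$, $t\geq N^{-2/\al}$ and $|F_N(\ux_N^0,\mu^0)|\leq1/C$.
\item For all $t\geq0$, the right-hand side of \eqref{eq:main} also bounds $\E\|\mu_N^t-\mu^t\|_{H^{-d}}^2$.
\end{enumerate}
\end{thm}

For small $s$ the dynamics creates the condition \eqref{eq:F} by itself. This gives our second result, which in dimensions three and four covers the whole range of \eqref{eq:RS}.

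\begin{thm}\label{thm:all}
Assume \eqref{eq:model} with $0<s<\min\{2,d-2\}$. There is a constant $C$, depending only on $d,s,\sigma,\M$ and $\|\mu^0\|_{L^\infty}$, such that for all $N\geq2$ and every pairwise distinct $\ux_N^0$,
\[
\sup_{t\geq0}\E|F_N(\ux_N^t,\mu^t)|\leq C\big(|F_N(\ux_N^0,\mu^0)|+N^{\frac sd-1}\big).
\]
\end{thm}

The additive error cannot be reduced in either theorem.

\begin{prop}\label{prop:sharp}
Assume \eqref{eq:model}, and let $\al\in(s,d)$ and $\mu^0=\indic_{[0,1]^d}$. There are $c,A>0$ such that for all large $N=n^d$, some configuration satisfying \eqref{eq:F} has $F_N(\ux_N^0,\mu^0)=0$ and
\[
\E\big(|F_N(\ux_N^t,\mu^t)|\wedge1\big)\geq cN^{\frac sd-1}\qquad\text{at }t=N^{-2/\al}.
\]
\end{prop}

\begin{remark}\label{rem:iid}
Independent samples from $\mu^0$ satisfy \eqref{eq:F} with probability at least $1-1/N$ if $A$ is large. Indeed, for $N^{-1/\al}\leq r\leq1$, the ball $B(x_i^0,r)$ contains $ANr^\al$ other points with probability at most $(Cr^{d-\al}/A)^{ANr^\al}\leq N^{-cA}$, and one sums over $i$ and dyadic $r$. For such samples $\E F_N\leq0$, so $\E|F_N|\lesssim N^{s/d-1}$ by \eqref{eq:equiv} below. Thus Theorem \ref{thm:main} contains uniform-in-time propagation of chaos for every bounded $\mu^0$ and every $0<s<d$.
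\end{remark}

\begin{remark}
The natural complete statement is Theorem \ref{thm:all} for all $0<s<d$, and we do not prove it. For $s\geq\min\{2,d-2\}$ we need \eqref{eq:F}. For conservative flows with $s\geq d-2$ we also need the truncation, because we have no useful moment bound for the energy on the rare event where the bootstrap fails. We do not treat the logarithmic case, or the more general potentials and matrices allowed in \cite{RS23}.
\end{remark}

\subsection{Comparison with prior results}
The closest works are \cite{RS23} and the paper of Hess-Childs, Rosenzweig and Serfaty \cite{HCRS25}. The latter proves a commutator estimate with the sharp error $N^{s/d-1}$ and uses it to improve the rate in \eqref{eq:RS}, again for $s<d-2$. The mean-field limit for conservative flows with noise and $d-2<s<d$ is stated as an open problem in \cite[Section 1.4]{RS23}.

Entropy methods work with the joint law of the particles and require random initial data. They include \cite{JW18,GLM21} for forces in $W^{-1,\infty}$, and the modulated free energy \cite{BJW19} for gradient flows. For periodic gradient flows with $d-2\leq s<d$, the rate $N^{s/d-1}$ holds for the modulated free energy uniformly in time \cite{CdCRS23}. Whole-space results, conditional on bounds for $\nabla^2\log\mu$, are in \cite{RS24a}. For suitable random data and $s<d/2$, the smaller error $N^{-1}$ is obtained in \cite{DGR26}. By Proposition \ref{prop:sharp}, this is impossible in an estimate of the form \eqref{eq:main}.

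Several of our tools have precedents. The minimization defining $\Psi$ is the sum-of-norms clustering problem \cite{HJBV11,LOL11}. We use it much as Graf's convex function \cite{Gra90} is used in $N$-body scattering. Without noise, a macroscopic distance is propagated together with a microscopic non-concentration bound in \cite{Hau09,NS26}. Duhamel's formula for a smoothed empirical measure, combined with Girsanov transforms on a few particles, appears in \cite{CRT26} for confined systems with small forces in $L^k$, $k>d$. The truncation of $\g$ used for \eqref{eq:coer} is taken from \cite{HCRS25}.

\subsection{Organization of article}
Section \ref{sec:ME} contains static estimates. Section \ref{sec:PDE} treats the limiting equation, and Section \ref{sec:N} treats groups of strongly interacting particles. In Section \ref{sec:small} we set up the bootstrap and control the small scales. In Section \ref{sec:Gron} we control the large scales and prove the main results.

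\subsection{Notation}
Rescaling time and $\M$, we take $\sigma=1$. We put
\[
K=\M\nabla\g,\qquad a=\frac{d-s}2,\qquad\vep=N^{\frac sd-1},\qquad b=N^{-1/s},\qquad\la=hN^{-1/d},
\]
where $h\in(0,1]$ is fixed. Only Subsection \ref{ssec:sharp} uses $h\neq1$. Note that $K$ is odd and $z\cdot K(z)\geq0$. Lowering $\al$ preserves \eqref{eq:F} and strengthens Theorem \ref{thm:main}, so we assume
\[
\al=s+2\ga,\qquad0<\ga<\tfrac14\min\{1,s,d-s\}.
\]
We write $X\lesssim Y$ if $X\leq CY$ with $C$ independent of $N$, of time and of the configuration, and $X\sim Y$ if also $Y\lesssim X$. Balls are open. The kernel of $e^{t\Delta}$ is $\ps_t$. Finally, $\zeta(z)=(1+|z|)^{-d-1}$ and $\zeta_\La(z)=\zeta(\La z)$.

\section{Modulated energy and commutator estimates}\label{sec:ME}
\subsection{Splitting the modulated energy}
Fix a smooth radial $\chi$, supported in $B(0,1)$ and equal to one on $B(0,1/2)$. Define $\g^\la$ by $\widehat{\g^\la}(\xi)=\chi(\la\xi)\hat\g(\xi)$, where $\hat\g=c|\xi|^{-2a}$, and let $K^\la=\M\nabla\g^\la$. By scaling,
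\begin{equation}\label{eq:tail}
|\g-\g^\la|(z)+|z|\,|K-K^\la|(z)\lesssim|z|^{-s}\zeta(z/\la).
\end{equation}
We measure large and small scales by
\[
\|\nu\|_*^2=\int_{|\xi|\leq1/\la}\frac{|\hat\nu(\xi)|^2}{|\xi|^{2a}}\,d\xi,\qquad E_{\beta,R}(\ux_N)=\frac1{N^2}\sum_{i\neq j}w_{\beta,R}(x_i-x_j),\qquad w_{\beta,R}(z)=\frac{\zeta(z/\la)}{(R+|z|)^\beta}.
\]
The seminorm $\|\cdot\|_{**}$ is defined like $\|\cdot\|_*$, with $2/\la$ in place of $1/\la$.

\begin{lemma}\label{lem:static}
Let $\mu\geq0$ be bounded with mass at most one, let $\ux_N$ have empirical measure $\mu_N$, and set $\nu=\mu_N-\mu$. Then
\begin{gather}
\mu_N(B(x,r))\leq C_{d,s}\big(\|\mu\|_{L^\infty}r^d+r^{s/2}\|\nu\|_*\big)\qquad\forall r\geq\la,\label{eq:ball}\\
E_{s,\la}(\ux_N)+\|\nu\|_{**}^2\lesssim\|\nu\|_*^2+\vep.\label{eq:mid}
\end{gather}
If the points are distinct and $F_N^\la$ denotes \eqref{eq:ME} with $\g^\la$ in place of $\g$, then
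\begin{gather}
|F_N-F_N^\la|\lesssim E_{s,0}(\ux_N)+\la^{d-s},\label{eq:split}\\
\|\nu\|_*^2+E_{s,0}(\ux_N)\leq CF_N+C'\vep.\label{eq:coer}
\end{gather}
The constants depend on an upper bound for $\|\mu\|_{L^\infty}$. The one in \eqref{eq:split} does not depend on $h$.
\end{lemma}
\begin{proof}
Take a Schwartz function $\varphi\geq0$ with $\varphi\geq1$ on $B(0,\sqrt d)$ and $\hat\varphi$ supported in the unit ball. Testing $\nu$ against $\varphi((\cdot-x)/r)$ gives \eqref{eq:ball}. Tiling $\R^d$ by cubes $Q$ of side $\la$, we get
\[
\la^{-s}\iint\zeta\Big(\frac{x-y}\la\Big)d\mu_N^{\otimes2}\lesssim\la^{-s}\sum_Q\mu_N(Q)^2\leq\la^{2a}\|\la^{-d}\varphi(\cdot/\la)\ast\mu_N\|_{L^2}^2\lesssim\|\nu\|_*^2+\vep.
\]
The left-hand side controls both $E_{s,\la}$ and $\la^{2a}\int e^{-\la^2|\xi|^2}|\hat\mu_N|^2d\xi$. This proves \eqref{eq:mid}. The bound \eqref{eq:split} follows from \eqref{eq:tail}.

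For \eqref{eq:coer}, split $\g=c\int_0^\infty t^{a-1}\ps_t\,dt$ at $t=\la^2$. The part $t>\la^2$ equals $C\la^{-s}$ at the origin. Its Fourier transform is nonnegative, and is $\gtrsim|\xi|^{-2a}$ for $|\xi|\leq1/\la$. The part $t<\la^2$ is nonnegative, has integral $C\la^{d-s}$, and is $\gtrsim|z|^{-s}$ for $|z|\leq\la$. So $F_N+C\vep$ controls $\|\nu\|_*^2$ and the terms of $E_{s,0}$ with $|x_i-x_j|\leq\la$. The other terms are controlled by \eqref{eq:mid}.
\end{proof}

In particular, using $|\hat\nu|\leq2$ for the last bound,
\begin{equation}\label{eq:equiv}
F_N\geq-C\vep,\qquad|F_N|+\vep\sim\|\nu\|_*^2+E_{s,0}+\vep,\qquad\|\nu\|_{H^{-d}}^2\lesssim\min\{1,\|\nu\|_*^2+\vep\}.
\end{equation}

\subsection{A commutator estimate}
Call $\La$ \emph{dyadic} if $\La=2^{-j}/\la$ with $j\geq0$ an integer. A \emph{test function of frequency $\La$} is a function $\phi$ with $\|\phi\|_{\dot H^a}=1$ and $\hat\phi$ supported in $\{\La/2\leq|\xi|\leq\La\}$. For such $\phi$ and a positive measure $\pi$, set
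\[
\phi^*=(\La^d\zeta_\La\ast|\phi|^2)^{1/2},\qquad\Rs_\La=\La^s\|\zeta_\La\ast\pi\|_{L^\infty}.
\]
Write $\phi$ as its convolution with a Schwartz kernel at scale $1/\La$. Cauchy--Schwarz and Fubini then give
\begin{equation}\label{eq:max}
|\nabla^m\phi(x)|\lesssim\La^m(1+\La|x-y|)^d\phi^*(y)\quad(m\leq2),\qquad\int(\phi^*)^2d\pi\lesssim\Rs_\La.
\end{equation}
Distinguishing whether or not $|x-y|\leq1/\La$, we deduce
\begin{equation}\label{eq:lip}
|\nabla\phi(x)-\nabla\phi(y)|\lesssim\La^2|x-y|\big(\phi^*(x)+\phi^*(y)\big).
\end{equation}
Define the symmetric bilinear form
\[
\Bc(\pi,\nu)[\phi]=\frac12\iint K^\la(x-y)\cdot(\nabla\phi(x)-\nabla\phi(y))\,d\pi(y)\,d\nu(x).
\]

\begin{lemma}\label{lem:comm}
Let $\pi\geq0$ have mass at most two and satisfy $\pi(B(x,r))\lesssim r^\al$ for $r\geq\la$. Put $\ms(\La)=\min\{\La,\La^{-1}\}^{\ga/2}$. There is $\vartheta=\vartheta(d,s,\al)>0$ such that for every dyadic $\La$, every test function $\phi$ of frequency $\La$ and every finite signed measure $\nu$,
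\[
\Rs_\La\lesssim\Rs_1^\vartheta\,\ms(\La)^2,\qquad|\Bc(\pi,\nu)[\phi]|\lesssim\La^2\ms(\La)\,\Rs_1^\vartheta\,\|\nu\|_{**}.
\]
\end{lemma}
\begin{proof}
We have $\Rs_\La\lesssim\min\{\La^{-2\ga},\La^s\}\leq\ms(\La)^4$ and $\Rs_\La\leq\max\{\La,\La^{-1}\}^{d+1}\Rs_1$. Interpolating gives the first bound.

Decompose $K^\la=\sum_\Ga K_\Ga$ over dyadic $\Ga$, where $\hat K_\Ga=(\chi(\xi/\Ga)-\chi(2\xi/\Ga))\hat K$. Then $K_\Ga(z)=\Ga^{s+1}K_1(\Ga z)$ with $K_1$ Schwartz. The contribution of $K_\Ga$ is $\frac12\int G_\Ga\,d\nu$, where
\[
G_\Ga(x)=\int K_\Ga(x-y)\cdot(\nabla\phi(x)-\nabla\phi(y))\,d\pi(y)=\nabla\phi\cdot(K_\Ga\ast\pi)-K_\Ga\ast(\pi\nabla\phi).
\]
Since $\hat G_\Ga$ is supported in $\{|\xi|\leq\Ga+\La\}$, it suffices to bound $\sum_\Ga\|G_\Ga\|_{\dot H^a}$. By Cauchy--Schwarz and \eqref{eq:max},
\[
\|\zeta_\Ga\ast(\phi^*\pi)\|_{L^2}^2\leq\|\zeta_\Ga\ast\pi\|_{L^\infty}\|\zeta_\Ga\|_{L^1}\int(\phi^*)^2d\pi\lesssim\Ga^{-2(a+s)}\Rs_\Ga\Rs_\La.
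\]
If $\Ga\geq\La$, the mean value theorem and \eqref{eq:max} give $|G_\Ga|\lesssim\La^2\Ga^s\zeta_\Ga\ast(\phi^*\pi)$. Hence $\|G_\Ga\|_{\dot H^a}\lesssim\La^2(\Rs_\Ga\Rs_\La)^{1/2}$.

If $\Ga<\La$, we estimate the two terms of $G_\Ga$ separately. We have $|K_\Ga\ast\pi|\lesssim\Ga\Rs_\Ga$. The second term has frequencies at most $\Ga$ and is $\lesssim\La\Ga^{s+1}\zeta_\Ga\ast(\phi^*\pi)$. Hence $\|G_\Ga\|_{\dot H^a}\lesssim\La\Ga\big(\Rs_\Ga+(\Rs_\Ga\Rs_\La)^{1/2}\big)$. We conclude by inserting the first bound and summing over $\Ga$.
\end{proof}

\section{The mean-field equation}\label{sec:PDE}
\begin{prop}\label{prop:PDE}
There is a weakly continuous curve of probability densities $\mu^t$, starting from $\mu^0$, such that
\begin{equation}\label{eq:decay}
\|\mu^t\|_{L^\infty}\leq\Bs(1+t)^{-d/2},\qquad\Bs=\Bs(d,\|\mu^0\|_{L^\infty}),
\end{equation}
and such that for every smooth $\phi$ which is bounded together with its derivatives,
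\begin{equation}\label{eq:weak}
\frac d{dt}\int\phi\,d\mu^t=\int\Delta\phi\,d\mu^t+\frac12\iint K(x-y)\cdot(\nabla\phi(x)-\nabla\phi(y))\,d\mu^t(x)\,d\mu^t(y).
\end{equation}
\end{prop}
\begin{proof}
For $s<d-2$, it is shown in \cite[Section 3]{RS23} that there is a global nonnegative solution with conserved mass and $\|\mu^t\|_{L^\infty}\leq\min\{\|\mu^0\|_{L^\infty},(4\pi t)^{-d/2}\}$. That proof uses two properties of $\g$. The contraction argument needs $\nabla\g\in L^1+L^\infty$. The $L^p$ bounds and the argument of Carlen and Loss \cite{CL95} need the contribution of the drift to $\frac d{dt}\int\mu^p$, which is $(p-1)\theta\int\mu^p\,\Delta\g\ast\mu$, to be nonpositive. Both properties also hold for $s=d-2$.

For $s>d-2$, that is $a<1$, replace $\g$ by $\g_\epsilon=c\int_0^\infty(t+\epsilon)^{a-1}\ps_t\,dt$. Then $|\nabla\g_\epsilon|\leq\min\{|\nabla\g|,C_\epsilon|z|^{1-d}\}$, and
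\[
-\Delta\g_\epsilon\ast\mu=c(1-a)\int_0^\infty(t+\epsilon)^{a-2}(\mu-\ps_t\ast\mu)\,dt .
\]
By H\"older's inequality $\int\mu^p(\mu-\ps_t\ast\mu)\geq0$. So both properties hold, and we obtain solutions $\mu_\epsilon$ satisfying \eqref{eq:decay}. Their weak formulation gives $|\frac d{dt}\int\phi\,d\mu_\epsilon^t|\lesssim\|\nabla^2\phi\|_{L^\infty}$. The curves are therefore tight and equicontinuous on bounded time intervals, and a subsequence converges weakly for every $t$. The integrands in \eqref{eq:weak} converge locally uniformly off the diagonal and are $O(|x-y|^{-s})$, so \eqref{eq:decay} lets us pass to the limit.
\end{proof}

Only \eqref{eq:decay} and \eqref{eq:weak} are used below. Uniqueness in this class then follows from Theorem \ref{thm:main}(iii) and Remark \ref{rem:iid}.

\section{$N$-particle dynamics}\label{sec:N}
\subsection{Short-range forces of arbitrary strength}
Let $k\geq1$ and $\delta>0$. Let $\phi\in C^2(\R^d)$ be bounded, with bounded gradient and with Hessian of operator norm at most $1/2$. For $\ux\in(\R^d)^k$ define
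\[
\Psi_\phi(\ux)=\min_{\uz\in(\R^d)^k}\Big\{\frac12|\ux-\uz|^2+\delta\sum_{i<j}|z_i-z_j|+\sum_i\phi(z_i)\Big\}.
\]
The expression in braces is $\frac12$-strongly convex in $\uz$. So the minimizer $\uz^\phi(\ux)$ is unique and $2$-Lipschitz, and $\nabla\Psi_\phi=\ux-\uz^\phi$. In particular $|\Delta\Psi_\phi|\leq3dk$ almost everywhere.

\begin{lemma}\label{lem:env}
We have $|x_i-z_i^\phi|\leq k\delta+\|\nabla\phi\|_{L^\infty}$, and
\begin{equation}\label{eq:fuse}
\nabla_i\Psi_\phi-\nabla_j\Psi_\phi=x_i-x_j\qquad\text{whenever }|x_i-x_j|\leq2\delta.
\end{equation}
Moreover, $\Delta\Psi_0\geq d\,\indic_{\{\min_{i\neq j}|x_i-x_j|<2\delta\}}$ almost everywhere.
\end{lemma}
\begin{proof}
The optimality condition reads $x_i=z_i+\nabla\phi(z_i)+\delta\sum_{l\neq i}e_{il}$, where $e_{il}=-e_{li}$ is a subgradient of $|\cdot|$ at $z_i-z_l$. This gives the first bound. Suppose $z_i\neq z_j$, so that $e_{ij}=(z_i-z_j)/|z_i-z_j|$. Monotonicity of subgradients gives $(e_{il}-e_{jl})\cdot e_{ij}\geq0$ for $l\neq i,j$. Hence
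\[
(x_i-x_j)\cdot e_{ij}\geq\tfrac12|z_i-z_j|+2\delta>2\delta.
\]
So $|x_i-x_j|\leq2\delta$ forces $z_i=z_j$, which is \eqref{eq:fuse}. Finally, $\Psi_0$ is convex, being an infimal convolution of convex functions. On $\{|x_i-x_j|<2\delta\}$, by \eqref{eq:fuse}, its second derivative equals one in $d$ orthonormal directions which move $x_i$ and $x_j$ oppositely.
\end{proof}

The next proposition assumes no quantitative bound on the forces $G_{ij}$.

\begin{prop}\label{prop:cluster}
Let $\tau$ be a stopping time, and suppose that on $[0,\tau)$,
\[
dx_i=\Big(U_i+\sum_{j\neq i}G_{ij}\Big)dt+\sqrt2\,dW_i,\qquad1\leq i\leq k,
\]
with progressively measurable, locally bounded coefficients. Assume that $|U_i|\leq V$, that $G_{ij}=-G_{ji}$, that $G_{ij}\cdot(x_i-x_j)\geq0$, and that $G_{ij}=0$ when $|x_i-x_j|>\delta$. Let $T>0$, $u\geq1$ and $D=\delta+u\sqrt T+VT$. Then, with probability at least $1-Cke^{-u^2}$,
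\[
\sup_{t<T\wedge\tau}\max_i|x_i^t-x_i^0|\leq Ck^2D,\qquad\int_0^{T\wedge\tau}\indic_{\{\min_{i\neq j}|x_i^t-x_j^t|\leq\delta\}}\,dt\leq Ck^4\delta D,
\]
where $C$ depends only on $d$.
\end{prop}
\begin{proof}
The noise is nondegenerate, so after localization It\^o's formula applies to functions in $W^{2,\infty}_{loc}$ \cite[Section 2.10]{Kry80}.

Let $L=C_1kD$ with $C_1$ large. Fix $i$ and a signed coordinate vector $e$. One of the $k$ slabs $\{8jL<(x-x_i^0)\cdot e<8(j+1)L\}$, $0\leq j<k$, contains no initial point. Let $\Pi$ be its midplane. Choose $\phi\geq0$, equal to $cL^2$ within distance $L$ of $\Pi$ and vanishing beyond distance $2L$, with $|\nabla\phi|\leq L/2$ and $|\nabla^2\phi|\leq1/2$. Here $c>0$ is absolute. Put $\Phi=\Psi_\phi-\Psi_0$. Using each minimizer as a competitor in the other problem,
\[
\sum_l\phi(z_l^\phi)\leq\Phi(\ux)\leq\sum_l\phi(z_l^0).
\]
Both $z_l^\phi$ and $z_l^0$ lie within distance $L$ of $x_l$. So $\Phi$ vanishes at time zero, and $\Phi\geq cL^2$ when $x_i\in\Pi$.

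By \eqref{eq:fuse}, $\nabla_l\Phi=\nabla_j\Phi$ whenever $G_{lj}\neq0$, so the forces $G_{lj}$ drop out of It\^o's formula for $\Phi$. Since $|\nabla_l\Phi|\leq2L$, the martingale part has bracket at most $8kL^2T$. Thus, with probability at least $1-e^{-u^2}$,
\[
\sup_{t<T\wedge\tau}\Phi(\ux^t)\leq6dkT+2kLVT+4uL\sqrt{kT}\leq CkLD<cL^2 .
\]
On this event $x_i$ does not reach $\Pi$. A union bound over $i$ and $e$ gives the first estimate.

For the second, apply It\^o's formula to $\Psi_0$. The forces $G_{ij}$ contribute $\sum_{i<j}G_{ij}\cdot(x_i-x_j)\geq0$. Since $|\nabla_i\Psi_0|\leq k\delta$, the increment of $\Psi_0$ is at most $Ck^4\delta D$, and the $U_i$ contribute at most $k^2\delta VT$ in absolute value. With probability at least $1-e^{-u^2}$, the martingale part stays above $-2k^{3/2}\delta u\sqrt T$. Hence $\int_0^{T\wedge\tau}\Delta\Psi_0(\ux^t)\,dt\leq Ck^4\delta D$, and Lemma \ref{lem:env} concludes.
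\end{proof}

\subsection{Well-posedness and isolated groups}
By the \emph{$k$-particle system}, $2\leq k\leq N$, we mean \eqref{eq:SDE} with only $k$ particles and the same prefactor $1/N$. Its energy is $H=\frac1N\sum_{i<j\leq k}\g(x_i-x_j)$.

\begin{prop}\label{prop:WP}
From distinct initial points, the $k$-particle system has a unique global strong solution, and almost surely no collision occurs.
\end{prop}
\begin{proof}
There is a unique solution up to the first time $\tau$ at which the minimal distance has lower limit zero. Split the force at the range $\delta=2^{-n/(s+2)}$, so that $V\leq C\delta^{-s-1}$. Apply Proposition \ref{prop:cluster} with $u=n$ on each dyadic interval of length $2^{-n}$ in $[0,n]$. By Borel--Cantelli, the paths are uniformly continuous on $[0,\tau)$ when $\tau<\infty$. They then converge as $t\uparrow\tau$, and some maximal set $S$ of at least two particles has a common limit.

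Let $I=\sum_{i\in S}|x_i-\bar x|^2$, where $\bar x$ is the center of mass of $S$, and apply It\^o's formula to $\log I$. The Laplacian is nonnegative because $d(|S|-1)\geq2$. The internal forces contribute nonnegatively because $z\cdot K(z)\geq0$. The field of the other particles is Lipschitz near the collision point, so its contribution stays bounded as $t\uparrow\tau$. Hence the local martingale part tends to $-\infty$. This has probability zero, since a continuous local martingale is a time-changed Brownian motion.
\end{proof}

\begin{lemma}\label{lem:iso}
For the $k$-particle system, the following hold.
\begin{enumerate}[(i)]
\item If $\theta=0$, the law of $\ux^t$ has a density bounded by $(4\pi t)^{-dk/2}$.
\item If $\theta>0$, then $\E H(\ux^t)^2\leq k^C\max\{1,b^2/t\}^3$, with $C=C(d,s,\theta)$.
\item If $s<d-2$, there is $p=p(d,s)>1$ such that $\E H(\ux^t)^p\leq H(\ux^0)^p$.
\end{enumerate}
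\end{lemma}
\begin{proof}
(i) This bound holds for every smooth, bounded, divergence-free drift \cite{CL95}. We smooth $\g$ near the origin and pass to the limit using Proposition \ref{prop:WP}.

For the other two parts, note that the generator $\mathcal L$ satisfies
\[
\mathcal LH^p=pH^{p-1}(\Delta H-\theta|\nabla H|^2)+p(p-1)H^{p-2}|\nabla H|^2.
\]
If $s<d-2$, Cauchy--Schwarz gives $|\nabla H|^2\leq C_{d,s}H(-\Delta H)$. So $\mathcal LH^p\leq0$ for $p$ close to one, which proves (iii).

(ii) Let $r=\min_{i\neq j}|x_i-x_j|$, so that $(b/r)^s\leq H\leq k^2(b/r)^s$. Use $\Psi_0$ with $\delta=(4k^3)^{1/s}r$. By Lemma \ref{lem:env},
\[
k^{3/2}\delta|\nabla H|\geq-\nabla\Psi_0\cdot\nabla H\geq\frac sN\big(r^{-s}-2k^3\delta^{-s}\big)=\frac s{2N}r^{-s}.
\]
(For fixed $k$, compare \cite[Lemma 3.2]{MNR26}.) Thus $b^2|\nabla H|^2$ lies between $k^{-C}H^{2+2/s}$ and $k^CH^{2+2/s}$, while $b^2|\Delta H|\leq k^CH^{1+2/s}$. It follows that $b^2\mathcal LH^2\leq k^C-H^3$, with a larger $C$. Since $3x^2-x^3\leq4$ for $x\geq0$,
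\[
(\partial_t+\mathcal L)\big((t/b^2)^3H^2\big)\leq b^{-2}(k^C+4)\qquad\text{for }t\leq b^2 .
\]
Localization and Fatou's lemma give (ii) for $t\leq b^2$. The Markov property gives it for $t>b^2$.
\end{proof}

\section{Evolution at small scales}\label{sec:small}
We now assume \eqref{eq:F}. The curve $\mu$ is either as in Proposition \ref{prop:PDE} or identically zero; the second case will serve for very large times. We fix $q\geq1$ and work up to time $N^q$, with $N$ large.

\subsection{Scales and stopping times}
Let $\ka>0$ be small, depending only on $d,s,\al$. Set
\begin{gather*}
\delta=bN^{2\ka/s},\qquad\rho=\delta\log^{20}N,\qquad\ell=\delta N^\ka,\qquad r_\flat=\delta N^{2\ka},\\
t_N=N^{-\frac1s-\frac1\al},\qquad r_\sharp=(N^{-1}\log^2N)^{1/\al}.
\end{gather*}
Thus $\delta\ll\rho\ll\ell\ll r_\flat\ll\sqrt{t_N}\ll r_\sharp\ll\la$ and $N^{-1}\delta^{-s}=N^{-2\ka}$. The first four lengths are $bN^{O(\ka)}$, while $\sqrt{t_N}/b$ is a positive power of $N$ independent of $\ka$.

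Two constants $A_1>2A$ and $\eta\in(0,1]$ will be chosen in Section \ref{sec:Gron}. In this section, constants $C$ do not depend on them, but the threshold for $N$ may. The symbol $\Lg$ denotes a fixed power of $\log N$, which may change from line to line. An event has \emph{overwhelming probability} if its complement has probability $O(N^{-m})$ for every $m$.

Let $[\pi]=\sup_{x,\,r\geq r_\sharp}r^{-\al}\pi(B(x,r))$, so that $[\mu_N^0]\leq2A$. Put $\tau_1=\inf\{t:[\mu_N^t]>A_1\}$. For $t\leq\tau_1$, every ball of radius $r_\sharp$ contains at most $k:=\lceil A_1\log^2N\rceil$ particles. Summing over dyadic shells, we also get
\begin{equation}\label{eq:shell}
\frac1N\sum_{j:\,|x_i-x_j|>\delta}\frac{\min\{|x_i-x_j|,R\}}{|x_i-x_j|^{s+1}}\leq CA_1R^{2\ga}+\Lg N^{-2\ka}\qquad\forall R\geq\delta.
\end{equation}
The case $R=\delta$ gives
\begin{equation}\label{eq:V}
\frac1N\sum_{j:\,|x_i-x_j|>\delta}|K(x_i-x_j)|\leq\frac{\Lg N^{-2\ka}}\delta\leq\frac1\ell .
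\end{equation}

Next we regularize the trajectories. Let
\[
P_i^t=\frac1N\sum_{j\neq i}\int_0^tK(x_i-x_j)\indic_{\{|x_i-x_j|\leq\delta\}}\,dt'
\]
be the displacement due to short-range forces. Call $[n\delta^2,(n+1)\delta^2)$ the $n$-th \emph{step}. On it, let $v_i=\delta^{-2}(P_i^{n\delta^2}-P_i^{(n-1)\delta^2})$, with $v_i=0$ if $n=0$. Define the adapted processes
\[
y_i^t=x_i^t-P_i^t+\int_0^tv_i\,dt',\qquad\bar\mu_N^t=\frac1N\sum_i\delta_{y_i^t},\qquad\nu^t=\bar\mu_N^t-\mu^t .
\]
In words, the short-range displacement of each step is spread evenly over the next step. We write $r_{ij}=|y_i-y_j|$, and let $\cs_i$ be the indicator that $r_{ij}\leq4\rho$ for some $j\neq i$.

Let $\tau_2$ be the first time $t$ at which, for some $i$ and $n$, one of the following fails:
\begin{align}
|x_i^t-x_i^{n\delta^2}|+|W_i^t-W_i^{n\delta^2}|&<\delta\log^{10}N&&\text{if }0\leq t-n\delta^2\leq\delta^2,\label{eq:step}\\
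|x_i^t-x_i^{n\ell^2}|+\frac1\rho\int_{n\ell^2}^t\indic_{\{\min_{j\neq i}|x_i-x_j|\leq6\rho\}}\,dt'&<\ell\log^{10}N&&\text{if }0\leq t-n\ell^2\leq\ell^2.\label{eq:window}
\end{align}
Finally, set
\[
\tau_3=\inf\{t:\|\nu^t\|_*\geq\eta\},\qquad\tau=\min\{\tau_1,\tau_2,\tau_3,N^q\},\qquad\E_t(\cdot)=\E(\indic_{\{t<\tau\}}\,\cdot\,).
\]

\begin{lemma}\label{lem:reg}
With overwhelming probability, $\tau_2>\tau_1\wedge N^q$. Moreover, the following hold on $[0,\tau]$.
\begin{enumerate}[(a)]
\item $|x_i-y_i|\leq\rho\,\cs_i$. In particular $[\bar\mu_N]\leq2^dA_1$, and \eqref{eq:shell} holds for the points $y_i$.
\item $dy_i=\sum_jf_{ij}\,dt+\sqrt2\,dW_i$, where $f_{ij}=-f_{ji}$ and
\[
|f_{ij}|\leq\frac\Lg\delta\quad\text{if }r_{ij}\leq4\rho,\qquad\Big|f_{ij}-\frac1NK(y_i-y_j)\Big|\leq\frac{C\rho(\cs_i+\cs_j)}{Nr_{ij}^{s+2}}\quad\text{if }r_{ij}>4\rho.
\]
\item On any interval $I\subset[0,\tau]$ of length at most $\ell^2$, each $y_i$ moves by at most $\Lg\ell$, and $\int_I\cs_i\,dt\leq\Lg N^{-\ka}\ell^2$.
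\end{enumerate}
\end{lemma}
\begin{proof}
Condition on the past at a time $n\delta^2$ or $n\ell^2$ before $\tau_1$, and join two particles if their distance is at most $r_\sharp/(2k)$. Each connected component has at most $k$ particles, because $k+1$ connected particles would lie in a ball of radius $r_\sharp$. Stop at $\tau_1$, or when some particle has moved by $r_\sharp/(8k)$. Until then, distinct components exert no short-range force on each other.

We apply Proposition \ref{prop:cluster} to each component, with $u=\log N$ and, by \eqref{eq:V}, $V=1/\ell$. For \eqref{eq:step} we take the range $\delta$ and $T=\delta^2$. For \eqref{eq:window} we take the range $6\rho$ and $T=\ell^2$. The resulting displacements are much smaller than $r_\sharp/k$, so the second stopping rule is never triggered. Since $k^4u=o(\log^{10}N)$, a union bound over polynomially many intervals proves the first claim.

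By \eqref{eq:step} and \eqref{eq:V}, $P_i$ varies by at most $C\delta\log^{10}N$ in one step, and the same bound follows for $|x_i-y_i|$. Also, $x_i=y_i$ unless $i$ came within distance $\delta$ of some $j$ during the current or the previous step. In that case $r_{ij}\leq C\delta\log^{10}N$, so $\cs_i=1$. This proves (a), and (c) follows from (a) and \eqref{eq:window}.

For (b), join $i$ and $j$ if they came within distance $\delta$ during the previous step. As above, each component $S$ has at most $k$ particles, so $r_{ij}\leq\rho$ for $i,j\in S$. Since $K$ is odd, $\sum_{i\in S}v_i=0$. Therefore $v_i=\sum_jv_{ij}$, where $v_{ij}=(v_i-v_j)/|S|$ if $i,j$ lie in the same component $S$, and $v_{ij}=0$ otherwise. Take
\[
f_{ij}=\frac1NK(x_i-x_j)\indic_{\{|x_i-x_j|>\delta\}}+v_{ij}.
\]
The stated bounds follow from $|v_i|\leq\Lg/\delta$, part (a) and the mean value theorem.
\end{proof}

\begin{lemma}\label{lem:drift}
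Let $I\subset[0,\tau]$ be an interval of length at most $\ell^2$. Let $R\geq\delta$ and $w_i\geq0$ be constant on $I$, and let the vectors $\xi_i(t)$ satisfy
\begin{equation}\label{eq:xi}
|\xi_i-\xi_j|\leq R^{-2}\min\{r_{ij},R\}(w_i+w_j)\qquad\text{on }I.
\end{equation}
Then
\[
\int_I\Big|\sum_{i,j}\xi_i\cdot f_{ij}\Big|\,dt\leq\frac{\ell^2}{R^2}\big(CA_1R^{2\ga}+\Lg N^{-\ka}\big)\sum_iw_i .
\]
\end{lemma}
\begin{proof}
By antisymmetry, the integrand is at most $R^{-2}\sum_iw_i\sum_j|f_{ij}|\min\{r_{ij},R\}$. In the inner sum, the indices with $r_{ij}\leq4\rho$ contribute at most $\Lg\cs_i$, and the others are bounded by \eqref{eq:shell}. Now use Lemma \ref{lem:reg}(c).
\end{proof}

\subsection{Counting particles in balls}
\begin{lemma}\label{lem:count}
\begin{enumerate}[(i)]
\item With overwhelming probability, for all $t\leq\tau$, $x\in\R^d$ and $r_\sharp\leq r\leq1$,
\[
\mu_N^t(B(x,2r))\leq C(A+A_1^2r^{2\ga})r^\al .
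\]
\item There is $k_0$, independent of $N$, with the following property. For each $t\geq t_N/2$, the probability that $t\leq\tau$ and some ball of radius $r_\flat$ contains more than $k_0$ of the $x_i^t$ is at most $N^{-q-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $t_0\leq t$, $x\in\R^d$, $r\geq r_\flat$ and $\Theta\in[1,N]$. For $t'\in[t_0,t]$, set
\[
R=(r^2+t-t')^{1/2},\qquad\psi(t',z)=\Theta(r/R)^de^{-|z-x|^2/(4R^2)},\qquad\phi=\log(1+\psi).
\]
Then $\partial_{t'}\phi+\Delta\phi+|\nabla\phi|^2=0$. So, apart from the forces $f_{ij}$, the increment of $\sum_i\phi(t',y_i)$ has the form $M-\frac12\langle M\rangle$ with $M$ a martingale. Hence, outside an event of probability $e^{-u}$, we have on $\{t\leq\tau\}$
\begin{equation}\label{eq:exp}
\sum_i\phi(t,y_i^t)\leq u+\sum_i\psi(t_0,y_i^{t_0})+\int_{t_0}^t\Big|\sum_{i,j}\nabla\phi(t',y_i)\cdot f_{ij}\Big|\,dt'.
\end{equation}
Direct differentiation gives
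\[
R|\nabla\phi|+R^2|\nabla^2\phi|\leq C\Big(1+\frac{|z-x|^2}{R^2}\Big)\min\{1,\psi\}\leq Q_R\,\zeta\Big(\frac{z-x}R\Big),
\]
where one may take $Q_R=C(r/R)^d$ if $\Theta=1$, and $Q_R=\Lg$ in general.

Cut $[t_0,t]$ into intervals of length $\ell^2$, the last possibly shorter. On each of them $R$ varies by a bounded factor and every $y_i$ moves by less than $R$. So \eqref{eq:xi} holds for $\xi_i=\nabla\phi(t',y_i)$ with $w_i=CQ_R\zeta((y_i-x)/R)$, where $R$ and $w_i$ are frozen at the left endpoint.

(i) Take $\Theta=1$, $t_0=0$ and $u=\log^2N\leq Nr^\al$. By \eqref{eq:F}, the initial sum in \eqref{eq:exp} is at most $CAN(r/R)^dR^\al\leq CANr^\al$. Likewise $\sum_iw_i\leq CA_1N(r/R)^dR^\al$. By Lemma \ref{lem:drift}, and since $\al+2\ga<d$, the last term of \eqref{eq:exp} is at most
\[
CA_1N\int_r^\infty\big(A_1R^{2\ga}+\Lg N^{-\ka}\big)\Big(\frac rR\Big)^dR^\al\,\frac{dR}R\leq CNr^\al\big(A_1^2r^{2\ga}+1\big).
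\]
The left-hand side of \eqref{eq:exp} is at least $cN\bar\mu_N^t(B(x,3r))$. Take a union bound over $t\in\ell^2\mathbb N_0$ up to $N^q$, over $r=2^jr_\sharp\leq2$, and over $x\in\ell\mathbb Z^d$. By Lemma \ref{lem:reg}(c), only centers within a polynomial distance of the initial points matter, so there are polynomially many choices. Parts (a) and (c) of that lemma extend the bound to all $t,x,r$.

(ii) Take $r=r_\flat$, $\Theta=N^\ka$ and $t_0=t-t_N/2$. Now $R\leq r_\sharp$ throughout, so $\sum_i\zeta((y_i-x)/R)\leq\Lg$. The initial sum in \eqref{eq:exp} is at most $\Lg N^\ka(r_\flat/\sqrt{t_N})^d\leq1$. The last term is at most $\Lg(t_N^\ga+N^{-\ka})\leq1$. Each $y_i^t\in B(x,2r_\flat)$ contributes at least $\frac\ka2\log N$ to the left-hand side. We conclude by taking $u=C_q\log N$ and a union bound over $x$.
\end{proof}

\subsection{The small-scale energy}
\begin{lemma}\label{lem:pair}
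Let $\beta\in\{s,\al\}$, $t_0=(t-\la^2)_+$ and $R_t=(r_\flat^2+t-t_0)^{1/2}$. Then
\[
\E_tE_{\beta,r_\flat}(\uy_N^t)\leq C_{d,\beta}\,\E_{t_0}E_{\beta,R_t}(\uy_N^{t_0}).
\]
\end{lemma}
\begin{proof}
Let $\psi^0(z)=(r_\flat^2+|z|^2)^{-\beta/2}(1+|z|^2/\la^2)^{-(d+1)/2}$. For $t'\in[t_0,t]$, put $\psi=e^{2(t-t')\Delta}\psi^0$ and $R=(r_\flat^2+t-t')^{1/2}\leq2\la$. Since $\beta<d$ and $\zeta(\cdot/\la)$ varies slowly at scale $R$,
\begin{equation}\label{eq:psi}
\psi\sim w_{\beta,R},\qquad R|\nabla\psi|+R^2|\nabla^2\psi|\lesssim w_{\beta,R}.
\end{equation}
For the second bound, put the derivatives on $\psi^0$ if $t-t'\leq r_\flat^2$, and on the heat kernel otherwise.

The process $\Phi(t')=\sum_{i\neq l}\psi(t',y_i-y_l)$ is a martingale plus a term with time derivative
\[
2\sum_l\sum_{i,j}\nabla\psi(t',y_i-y_l)\cdot f_{ij}.
\]
The terms $i=l$ may be included because $\nabla\psi(t',0)=0$. Cut $[t_0,t]$ into intervals $[t_n,t_{n+1}]$ as before. For fixed $l$, apply Lemma \ref{lem:drift} to $\xi_i=\nabla\psi(t',y_i-y_l)$, with $w_l=0$ and $w_i=C\psi(t_n,y_i^{t_n}-y_l^{t_n})$ for $i\neq l$. The condition \eqref{eq:xi} follows from \eqref{eq:psi} and $\xi_l=0$. Summing over $l$ and using optional stopping,
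\[
\E_{t_{n+1}}\Phi(t_{n+1})\leq\E_{t_n}\Phi(t_{n+1}\wedge\tau)\leq(1+\epsilon_n)\,\E_{t_n}\Phi(t_n),
\]
where $\epsilon_n=\ell^2R^{-2}(CA_1R^{2\ga}+\Lg N^{-\ka})$ with $R$ evaluated at $t_n$. Since $\sum_n\epsilon_n\leq CA_1\la^{2\ga}+\Lg N^{-\ka}\leq1$, the lemma follows from \eqref{eq:psi}.
\end{proof}

Define
\begin{gather*}
\Fc_0=|F_N(\ux_N^0,\mu^0)|+\vep,\qquad\Fc=\Fc_0+\sup_t\E_t\|\nu^t\|_*^2<\infty,\\
\ns^t=\frac1N\#\{(i,j):i\neq j,\ r_{ij}^t\leq2r_\flat\}.
\end{gather*}
We have $\E_{t_0}E_{s,R_t}(\uy_N^{t_0})\lesssim\Fc$, by \eqref{eq:coer} if $t_0=0$ and by \eqref{eq:mid} otherwise. Also $\ns\lesssim Nr_\flat^\al E_{\al,r_\flat}$ and $E_{\al,R}\leq R^{-2\ga}E_{s,R}$. Lemma \ref{lem:pair} therefore gives $\E_t\ns^t\lesssim Nr_\flat^s(r_\flat/R_t)^{2\ga}\Fc$. As $Nr_\flat^s=N^{O(\ka)}$, we obtain for small $\ka$
\begin{equation}\label{eq:pairs}
\E_tE_{s,r_\flat}(\uy_N^t)\lesssim\Fc,\qquad\E_t\ns^t\leq\begin{cases}N^{O(\ka)}\Fc,&t\geq0,\\N^{-\ka}\Fc,&t\geq t_N/2.\end{cases}
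\end{equation}
It remains to return to the true particles and to include the closest pairs. Call the initial data \emph{separated} if $\min_{i\neq j}|x_i^0-x_j^0|\geq N^{-1/\al}$.

\begin{lemma}\label{lem:close}
Suppose that $t\geq t_N$ or that the data are separated. There is an event $\Omega_t\subset\{t<\tau\}$ with $\Pb(\{t<\tau\}\setminus\Omega_t)\leq N^{-q-1}$ such that
\[
\E\big(\indic_{\Omega_t}E_{s,0}(\ux_N^t)\big)\leq C_{d,s}\,\E_tE_{s,r_\flat}(\uy_N^t)+\Lg N^{-\ka}\Fc .
\]
\end{lemma}
\begin{proof}
The pairs with $|x_i^t-x_j^t|\geq r_\flat$ contribute at most $CE_{s,r_\flat}(\uy_N^t)$. If $t<t_N$ and the data are separated, there are no other pairs, because each particle has moved by at most $\Lg t_N/\ell\ll N^{-1/\al}$. So let $t\geq t_N$. The pairs with $\delta<|x_i^t-x_j^t|<r_\flat$ contribute at most $\ns^t$, which is covered by \eqref{eq:pairs}.

Put $t_1=t-\delta^2$. Let $\Omega_t$ be the event that $t<\tau$ and that no ball of radius $r_\flat$ contains more than $k_0$ particles at time $t_1$. Its probability is as required by Lemma \ref{lem:count}(ii). Condition on the past at $t_1$, and join particles at distance at most $\rho$ at that time. We may assume that each component $S$ has at most $k_0$ particles. By \eqref{eq:step}, particles move by much less than $\rho$ on $[t_1,t\wedge\tau]$, so distinct components stay more than $\delta$ apart. The remaining pairs thus contribute at most $\frac2N\sum_SH_S$, where $H_S$ is the energy of $S$ at time $t$. At most $N\ns^{t_1}$ components have more than one particle. By \eqref{eq:pairs}, it suffices to show that the conditional expectation of $\indic_{\{t<\tau\}}H_S$ is at most $\Lg$.

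By \eqref{eq:V}, the drift exerted on a particle of $S$ by the other components is at most $1/\ell\leq1/\delta$ until $\tau$. Remove this stopped drift on $[t_1,t]$ by Girsanov's theorem. Under the new measure $\mathbb Q$, the particles of $S$ agree until $\tau$ with a solution $\tilde\ux$ of the $|S|$-particle system. Each $\mathbb Q$-moment of $d\Pb/d\mathbb Q$ is bounded independently of $N$. Fix $p\in(1,2]$ with $ps<d$. By H\"older's inequality, we only need
\[
\E_{\mathbb Q}\Big(H(\tilde\ux^t)^p\,\indic_{\{\max_{i\in S}|\tilde x_i^t-x_i^{t_1}|\leq\rho\}}\Big)\leq\Lg .
\]
If $\theta>0$, this follows from Lemma \ref{lem:iso}(ii), since $\delta\geq b$. If $\theta=0$, Lemma \ref{lem:iso}(i) bounds the left-hand side by $C(\rho/\delta)^{dk_0}(N^{-1}\rho^{-s})^p\leq\Lg$.
\end{proof}

\section{Gronwall argument}\label{sec:Gron}
We keep the setting of Section \ref{sec:small}. Constants may now depend on $A_1$.

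\subsection{An integral inequality for the large scales}
Define the stochastic convolution $Z^t$ by
\[
\hat Z^t(\xi)=-\frac{\sqrt2\,\mathrm i}N\sum_j\int_0^te^{-(t-t')|\xi|^2}e^{-\mathrm i\xi\cdot y_j^{t'}}\,\xi\cdot dW_j^{t'}.
\]
The stochastic integral $\hat Z^t(\xi)-\hat Z^{t'}(\xi)$ has bracket at most $CN^{-1}\min\{1,|t-t'||\xi|^2\}$. By the Burkholder--Davis--Gundy and Minkowski inequalities, for every $p\geq2$,
\begin{equation}\label{eq:Z}
\big(\E\|Z^t-Z^{t'}\|_*^p\big)^{1/p}\leq C_p\sqrt\vep\,\min\{1,|t-t'|^{1/2}/\la\}.
\end{equation}
Apply Kolmogorov's criterion on intervals of length $\la^2$ and take a union bound. This shows that $\sup_{t\leq N^q}\|Z^t\|_*\leq\vep^{1/4}$ with overwhelming probability.

Let $\omega(t)=t^{-1}\min\{t,t^{-1}\}^{\ga/4}$, which is decreasing and integrable on $(0,\infty)$. Let
\[
\bar\cs=\frac1N\sum_i\cs_i\leq\ns,\qquad\Ss=\Big(\Lg\bar\cs+N^{-\ka}\min\{1,E_{s,r_\flat}(\uy_N)+\ns\}\Big)^{1/2}.
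\]

\begin{prop}\label{prop:Volt}
For $t\leq\tau$, with a constant $C_1$ independent of $\eta$,
\begin{equation}\label{eq:Volt}
\|\nu^t-e^{t\Delta}\nu^0-Z^t\|_*\leq C_1\int_0^t\omega(t-t')\Big((\|\mu^{t'}\|_{L^\infty}+\eta)^\vartheta\|\nu^{t'}\|_*+\Ss^{t'}+\sqrt\vep\Big)dt'.
\end{equation}
Moreover, uniformly in $t$,
\begin{equation}\label{eq:xy}
\E_t\|\mu_N^t-\bar\mu_N^t\|_*^2=o(\Fc).
\end{equation}
\end{prop}
\begin{proof}
Put $\pi=\bar\mu_N+\mu$ and $\tilde f_{ij}=f_{ij}-\frac1NK^\la(y_i-y_j)$. By It\^o's formula, Lemma \ref{lem:reg}(b) and \eqref{eq:weak}, we have for each Fourier mode
\[
\nu^t=e^{t\Delta}\nu^0+Z^t+\int_0^te^{(t-t')\Delta}\big(\Bc(\pi,\nu)+\mathcal R_1-\mathcal R_2\big)^{t'}dt',
\]
where
\begin{align*}
\mathcal R_1[\phi]&=\frac1{2N}\sum_{i,j}\tilde f_{ij}\cdot(\nabla\phi(y_i)-\nabla\phi(y_j)),\\
\mathcal R_2[\phi]&=\frac12\iint(K-K^\la)(x-y)\cdot(\nabla\phi(x)-\nabla\phi(y))\,d\mu^{\otimes2}.
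\end{align*}
Let $\phi$ be a test function of dyadic frequency $\La$. Lemma \ref{lem:comm} applies to $\pi$, and $\Rs_1\lesssim\|\mu\|_{L^\infty}+\eta$ by \eqref{eq:ball}. Together with \eqref{eq:mid}, this gives
\[
|\Bc(\pi,\nu)[\phi]|\lesssim\La^2\ms(\La)\big((\|\mu\|_{L^\infty}+\eta)^\vartheta\|\nu\|_*+\sqrt\vep\big).
\]
By \eqref{eq:lip}, \eqref{eq:max}, \eqref{eq:tail} and Cauchy--Schwarz,
\[
|\mathcal R_2[\phi]|\lesssim\La^2\ms(\La)\,\vep,\qquad|\mathcal R_1[\phi]|\lesssim\La^2\ms(\La)\Big(\frac1N\sum_iJ_i^2\Big)^{1/2},\qquad J_i=\sum_j|\tilde f_{ij}|\,r_{ij}.
\]
Lemma \ref{lem:reg}(b) and \eqref{eq:tail} give $J_i\lesssim\Lg\cs_i+J_i'+J_i''$, where
\[
J_i'=\sum_{j:\,r_{ij}>4\rho}\frac{\rho\,(\cs_i+\cs_j)}{Nr_{ij}^{s+1}},\qquad J_i''=\frac1N\sum_{j:\,r_{ij}>4\rho}w_{s,0}(y_i-y_j).
\]
By \eqref{eq:shell}, the symmetric matrix with entries $\rho N^{-1}r_{ij}^{-s-1}\indic_{\{r_{ij}>4\rho\}}$ has row sums at most one. Schur's test gives $\frac1N\sum_i(J_i')^2\leq4\bar\cs$. By \eqref{eq:shell} with $R=\la$, we have $J_i''\leq N^{-\ka}$. Also $\frac1N\sum_iJ_i''\lesssim E_{s,r_\flat}+\ns$. Altogether $\frac1N\sum_iJ_i^2\lesssim\Ss^2$.

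By duality, these estimates bound each dyadic block of the integrand in $\dot H^{-a}$. Since $\sum_\La e^{-t\La^2/4}\La^2\ms(\La)\lesssim\omega(t)$, we obtain \eqref{eq:Volt}.

Finally, $|\phi(x_i)-\phi(y_i)|\lesssim\rho\La\phi^*(y_i)\cs_i$. The same duality gives $\|\mu_N-\bar\mu_N\|_*\lesssim(\rho/\la)\,\bar\cs^{1/2}$, and \eqref{eq:xy} follows from \eqref{eq:pairs}.
\end{proof}

\subsection{Estimates for polynomial times}
\begin{prop}\label{prop:poly}
There is $c_0>0$ such that the following holds when $N$ is large and $\Fc_0\leq c_0$. With overwhelming probability $\tau=N^q$, and $\Fc\lesssim\Fc_0$. For $t<N^q$,
\begin{equation}\label{eq:poly}
\E\|\mu_N^t-\mu^t\|_{H^{-d}}^2\lesssim\Fc_0,\qquad\E\big(|F_N(\ux_N^t,\mu^t)|\wedge N^q\big)\lesssim\Fc_0,
\end{equation}
where the second bound requires $t\geq t_N$ or separated data.
\end{prop}
\begin{proof}
\emph{Choice of constants.} Let $A_1$ be a large multiple of $A+\Bs$, and put $r_*=A_1^{-1/\ga}$. Then fix $\eta\leq r_*^\al$ with $C_1\|\omega\|_{L^1}(2\eta)^\vartheta\leq1/2$. With this choice, for every bounded $v\geq0$ on an interval starting at zero,
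\begin{equation}\label{eq:Gron}
v(t)\leq v_0+C_1\int_0^t\omega(t-t')(\|\mu^{t'}\|_{L^\infty}+\eta)^\vartheta v(t')\,dt'\quad\forall t\qquad\Longrightarrow\qquad v\leq Cv_0,
\end{equation}
with $C$ independent of the interval. Indeed, by \eqref{eq:decay}, $\|\mu^t\|_{L^\infty}\leq\eta$ after a fixed time $T_0$. On $[0,T_0]$, estimate $\sup_te^{-mt}v(t)$, with $m$ so large that $\int_0^\infty e^{-mt}\omega(t)\,dt$ is small. The part of the integral with $t'>T_0$ is at most $\frac12\sup v$ and can be absorbed.

\emph{Closing the bootstrap.} Work on the event of Lemma \ref{lem:count}(i). We claim that $\mu_N^\tau(B(x,2r))\leq A_1r^\al$ for all $r\geq r_\sharp$. For $r\leq r_*$ this follows from that lemma. For $r_*\leq r\leq1$ it follows from \eqref{eq:ball}, applied to $\bar\mu_N^\tau(B(x,3r))$, because $\|\nu^\tau\|_*\leq\eta\leq r^\al$. For $r\geq1$ it is trivial. The paths are continuous, so the claim implies $\tau_1>\tau$.

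Next, $\Ss\leq\Lg$, and $\int_I\Ss\,dt\leq\Lg N^{-\ka/2}\ell^2$ on the intervals $I$ of Lemma \ref{lem:reg}(c). As $\omega$ is decreasing,
\[
\int_0^t\omega(t-t')\Ss^{t'}dt'\leq\Lg(\ell^{\ga/2}+N^{-\ka/2})=o(1)\qquad\forall t\leq\tau.
\]
So \eqref{eq:Volt} and \eqref{eq:Gron} give, with overwhelming probability, $\|\nu^t\|_*\leq C\sqrt{c_0}+o(1)$ on $[0,\tau]$. This is less than $\eta$ if $c_0$ is small, and then $\tau_3>\tau$. Together with Lemma \ref{lem:reg}, this shows that $\tau=N^q$ with overwhelming probability.

\emph{The rate.} Multiply \eqref{eq:Volt} by $\indic_{\{t<\tau\}}\leq\indic_{\{t'<\tau\}}$ and take norms in $L^2(\Pb)$. Splitting the time integral at $t_N$ and using \eqref{eq:pairs},
\[
\int_0^t\omega(t-t')\big(\E_{t'}(\Ss^{t'})^2\big)^{1/2}dt'\leq\big(t_N^{\ga/4}N^{O(\ka)}+\Lg N^{-\ka/2}\big)\sqrt\Fc=o(\sqrt\Fc).
\]
By \eqref{eq:coer} and \eqref{eq:Z}, the function $v(t)=(\E_t\|\nu^t\|_*^2)^{1/2}$ satisfies the hypothesis of \eqref{eq:Gron} with $v_0=C\sqrt{\Fc_0}+o(\sqrt\Fc)$. Hence $\Fc\leq C\Fc_0+o(\Fc)$, so $\Fc\lesssim\Fc_0$.

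The bounds \eqref{eq:poly} now follow from \eqref{eq:equiv}, \eqref{eq:xy}, \eqref{eq:pairs} and Lemma \ref{lem:close}. The exceptional events have probability $O(N^{-q-1})$ and contribute $O(1/N)$.
\end{proof}

\subsection{Global-in-time estimates}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $R=N^{7/s}$ and $T=R^2N^{12}$, and take $q$ with $N^q>T$. We show that \eqref{eq:poly} also holds for $t\geq N^q$.

Apply Proposition \ref{prop:cluster} on $[t-T,t]$ to all $N$ particles, with range $R$, $V=CR^{-s-1}$ and $u=\log N$. Here $D\lesssim\sqrt T\log N$. With overwhelming probability, the time during which some pair is within distance $R$ is at most $CN^4R\sqrt T\log N<T$. So the first time $t'\geq t-T$ at which all distances are at least $R$ satisfies $t'\leq t$.

At time $t'$ the configuration is separated, satisfies \eqref{eq:F} with $A=1$, and has $F_N(\ux_N^{t'},0)\leq R^{-s}\leq\vep$. Restart at $t'$ by the strong Markov property, and use Proposition \ref{prop:poly} with the zero solution. This gives $\E(F_N(\ux_N^t,0)\wedge N^q)\lesssim\vep$. Moreover, by \eqref{eq:decay},
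\[
|F_N(\ux_N^t,\mu^t)-F_N(\ux_N^t,0)|\leq3\|\g\ast\mu^t\|_{L^\infty}\lesssim t^{-s/2}\leq\vep .
\]
In view of \eqref{eq:equiv}, this proves \eqref{eq:poly} for $t\geq N^q$.

Since $t_N\ll N^{-2/\al}$, we obtain \eqref{eq:main}, (i) and (iii) when $N$ is large and $\Fc_0\leq c_0$. Otherwise $\Fc_0\gtrsim1$, and these statements are trivial.

For (ii), note that $|F_N-2H/N|\leq C$. Suppose first that $N$ is large and $\Fc_0\leq c_0$. In both cases of (ii), Lemma \ref{lem:iso} gives $\E|F_N|^p\leq N^{C_2}$, for some $p>1$ and $C_2$ independent of $q$. So the event $\{|F_N|>N^q\}$ contributes at most $N^{C_2-q(p-1)}$, which is less than $\vep$ for $q$ large. In the remaining cases $\Fc_0\gtrsim1$. If $s<d-2$, Lemma \ref{lem:iso}(iii) gives $\E|F_N|\leq\Fc_0+C\lesssim\Fc_0$. In the second case of (ii), only bounded $N$ remain, and Lemma \ref{lem:iso}(ii) gives $\E|F_N|\leq C$.
\end{proof}

\subsection{Arbitrary initial configurations}
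\begin{proof}[Proof of Theorem \ref{thm:all}]
Let $\mathcal H=2H/N$, $\mathcal D=N^{-2}\sum_{i\neq j}|x_i-x_j|^{-s-2}$ and $\mathsf u=\g\ast\mu$. Then
\[
F_N=\mathcal H-\frac2N\sum_i\mathsf u(x_i)+\int\mathsf u\,d\mu .
\]
Since $s+2<d$, the functions $\nabla^2\mathsf u$ and $\partial_t\mathsf u=\Delta\g\ast\mu-\nabla\g\ast(\mu\,K\ast\mu)$ are bounded uniformly in time. The drift of $\mathcal H$ is at most $\Delta\mathcal H=-2s(d-s-2)\mathcal D$. Symmetrizing in $i$ and $j$, we see that the drift of the other two terms is at most $C(1+\mathcal H)$. By H\"older's inequality, $\mathcal H\leq\mathcal D^{s/(s+2)}$. So there is a constant $D_0$ such that $F_N$ has nonpositive drift whenever $\mathcal D\geq D_0$.

Let $\tau_0=\inf\{t:\mathcal D(\ux_N^t)\leq D_0\}$. Until $\tau_0$, the process $F_N+C\vep$ is a nonnegative local supermartingale. Hence
\begin{equation}\label{eq:super}
\E|F_N(\ux_N^{t\wedge\tau_0},\mu^{t\wedge\tau_0})|\lesssim\Fc_0 .
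\end{equation}
If a ball of radius $r$ contains $m\geq2$ particles at time $\tau_0$, then $m(m-1)(2r)^{-s-2}\leq D_0N^2$, so $m/N\leq Cr^{1+s/2}$. Because $s<2$, we may fix $\al\in(s,1+s/2)$. Then $\ux_N^{\tau_0}$ satisfies \eqref{eq:F} with a constant $A$, and it is separated for large $N$.

The shifted curve $\mu^{\tau_0+\cdot}$ still satisfies \eqref{eq:decay}. On $\{\tau_0\leq t\}$, apply Theorem \ref{thm:main}(i) and (ii) from time $\tau_0$, by the strong Markov property. Combined with \eqref{eq:super}, this proves the theorem for large $N$. For bounded $N$ it follows from Lemma \ref{lem:iso}(iii).
\end{proof}

\subsection{Sharpness of the rate}\label{ssec:sharp}
\begin{proof}[Proof of Proposition \ref{prop:sharp}]
We offset the negative energy of a lattice-like configuration by one close pair, which the noise then dissolves. Let $t$ be the time in the statement, so that $t_N\leq t=o(N^{-2/d})$. We use $\la=hN^{-1/d}$ with $h$ small. Below, $c_1$ and $C$ do not depend on $h$, and $o(\cdot)$ refers to $N\to\infty$ with $h$ fixed.

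Divide $[0,1]^d$ into $N$ equal cubes $Q$, and choose one uniform point in each, independently. Then
\[
\E F_N=-\sum_Q\iint_{Q\times Q}\g(x-y)\,dx\,dy=-2c_1\vep,\qquad\E E_{s,0}\leq Ch^{d-s}\vep,
\]
with $c_1>0$. Since $F_N\geq-C\vep$, the event $\{F_N\leq-c_1\vep\}$ has probability bounded below. By Markov's inequality, some realization in it has $E_{s,0}\leq Ch^{d-s}\vep$.

Starting from this realization, move $x_1$ towards $x_2$, avoiding the other points, until $F_N=0$. The resulting configuration $\ux_N^0$ satisfies \eqref{eq:F} with $A=A(d)$. Since $\sup_x\frac1N\sum_j(\sqrt t+|x-x_j|)^{-s}\leq C$, the move changes $F_N^\la$ and $E_{s,\sqrt t}$ by $O(1/N)=o(\vep)$. So, by \eqref{eq:split},
\[
F_N^\la(\ux_N^0,\mu^0)\leq(-c_1+Ch^{d-s}+o(1))\vep,\qquad E_{s,\sqrt t}(\ux_N^0)\leq(Ch^{d-s}+o(1))\vep .
\]

Proposition \ref{prop:poly} gives $\Fc=O(\vep)$ and $\Pb(\Omega_t)\to1$. We have $t=o(\la^2)$, and $\int_0^t\omega\lesssim N^{-\ga/(2d)}$. So \eqref{eq:Volt}, \eqref{eq:Z}, \eqref{eq:pairs} and \eqref{eq:xy} give $\E_t\|\mu_N^t-\mu^t-\nu^0\|_*^2=o(\vep)$. Consequently
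\[
\E_t|F_N^\la(\ux_N^t,\mu^t)-F_N^\la(\ux_N^0,\mu^0)|=o(\vep).
\]
By Lemmas \ref{lem:pair} and \ref{lem:close}, $\E(\indic_{\Omega_t}E_{s,0}(\ux_N^t))\leq(Ch^{d-s}+o(1))\vep$. Using \eqref{eq:split} again and fixing $h$ small, we get
\[
\E\big(\indic_{\Omega_t}F_N(\ux_N^t,\mu^t)\big)\leq-\tfrac12c_1\vep
\]
for large $N$. The negative part of $F_N$ is at most $C\vep\leq1$, so it is bounded by $|F_N|\wedge1$. The proposition follows.
\end{proof}

\end{document}
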